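# Exponential stability for the Vlasov–Poisson–Boltzmann system with specular reflection in an arbitrary smooth domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global solutions of the hard-sphere Vlasov–Poisson–Boltzmann system near a Maxwellian, with specular reflection, in every smooth bounded domain of $\mathbb R^3$, and prove that they converge exponentially to equilibrium. No convexity, analyticity or symmetry is assumed. The data may be discontinuous, have large amplitude, contain vacuum and decay only polynomially in velocity. Without the field, the solution is also unique.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be bounded, connected and $C^\infty$, with outer normal $n$. Fix $\kappa\ge0$. We study

$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=Q(F,F),\qquad E=-\nabla\phi,\qquad-\Delta\phi=\kappa(\rho-1),\tag{1}$$

where $\rho=\int F\,dv$. On $\partial\Omega$ we impose $F(t,x,v)=F(t,x,v-2(v\cdot n)n)$, and we call any function with this symmetry *specular*. The potential satisfies either $\partial_n\phi=0$ with $\int\phi=0$, or $\phi=0$ on $\partial\Omega$.

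The collision operator is $Q(F,F)=Q^+(F,F)-F\nu_F$, with

$$Q^+(F,G)=\iint B\,F(v')G(v_*')\,d\sigma\,dv_*,\qquad \nu_F=\int B\,F(v_*)\,dv_*,\qquad B=|v-v_*|.$$

Here $d\sigma$ is the uniform probability on $S^2$ and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Note that $Q^+$ is symmetric in $F,G$.

Write $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. Norms in $v$ are denoted $|\cdot|_p$. Norms in $x$ or $(x,v)$ are denoted $\|\cdot\|_p$, with $\|\cdot\|=\|\cdot\|_2$. Put

$$\|f\|_w=\|\langle v\rangle^6f\|,\qquad m_F(t,x)=|\langle v\rangle^8F|_2 .$$

A *weak solution* is a function $F\ge0$, weakly continuous in time with values in $L^2$, with $m_F\in L^\infty_{\rm loc}([0,\infty);L^{200}(\Omega))$, such that

$$\Big[\iint F\Psi\Big]_0^t=\int_0^t\!\!\iint F(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)\Psi+Q(F,F)\Psi$$

for all specular $\Psi\in C^1_c([0,\infty)\times\bar\Omega\times\mathbb R^3)$. In this class $E$ is bounded and $Q(F,F)\in L^2$, locally in time, so no renormalization is involved.

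Let $\mathcal R$ be the space of infinitesimal rigid motions tangent to $\partial\Omega$. As usual, we assume that the datum has the same conserved quantities as $\mu$:

$$\iint F_0=|\Omega|,\qquad\iint|v|^2F_0+\int\phi_0(\rho_0-1)=3|\Omega|,\qquad\iint Z\cdot v\,F_0=0\quad(Z\in\mathcal R).\tag{2}$$

**Theorem 1.** There are $\lambda,C_0>0$ depending only on $\Omega,\kappa$, and for each $M\ge2\sup\langle v\rangle^{10}\mu$ there is $\varepsilon>0$, with the following property. Let $F_0\ge0$ satisfy (2) and

$$\|(\langle v\rangle^{10}F_0-M)_+\|_{200}\le M,\qquad\|F_0-\mu\|_w\le\varepsilon .$$

Then (1) has a global weak solution with datum $F_0$. It conserves the quantities in (2), and

$$\|F(t)-\mu\|_w\le C_0e^{-\lambda t}\|F_0-\mu\|_w,\qquad\|E(t)\|_\infty\le C_Me^{-\lambda t/3}.$$

Moreover, $\sup_t\|(\langle v\rangle^{10}F(t)-M)_+\|_p<\infty$ for every $p\in[200,\infty)$ for which this norm is finite at $t=0$.

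In particular, if $F_0\le M\langle v\rangle^{-10}$, interpolation gives exponential convergence in every $L^p$ with $2\le p<\infty$. The exponents are not optimized.

**Theorem 2.** If $\kappa=0$, this solution is mild: it solves the Boltzmann equation along almost every billiard trajectory. It is the only nonnegative mild solution with datum $F_0$ and $m_F\in L^\infty_{\rm loc}L^{200}$.

We do not prove uniqueness for $\kappa>0$, and we do not prove that $F$ is bounded.

### Previous results

Guo [13] proved stability of $\mu$ for (1) on the torus. In bounded domains the best previous results are these.

- With specular reflection, Mischler [19] constructed renormalized solutions for large data. Their long-time behaviour is known through compactness, without a rate [7].
- Cao, Kim and Lee [4] proved well-posedness and exponential stability for *diffuse* reflection in *convex* domains. Chen and Jin [5] recently treated *inflow* conditions in convex domains with a confining field.
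- Kim and Lee [16] treated specular reflection in strictly convex domains with a small *prescribed* $C^{2,\gamma}$ potential. They describe this as a first step toward the self-consistent problem.
- Specular reflection with a self-consistent field has been handled for *regularizing* collision operators: the Landau operator in general domains [10], and the non-cutoff operator in unions of cubes [6].

To my knowledge, Theorem 1 with $\kappa>0$ is new even for a ball.

For $\kappa=0$, stability with specular reflection was known in strictly convex domains [14, 16], in analytic non-convex cylinders [17], and in solids of revolution with an analytic convex section [18]. Those papers obtain $L^\infty$ bounds. Theorem 2 removes all the geometric restrictions, working in $L^p$ with $p<\infty$.

### Method

Our key estimate resembles one of Ko, Kim and Lee [18]. In their approach, one need not understand a chaotic billiard. It suffices to pull the bad events back along the flow and show that, seen from a position $x$, the bad velocities have small measure, because collisions average over velocities. They prove this at *every* $x$, using analyticity and axial symmetry. A self-consistent field destroys both.

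We prove a similar bound that holds outside an exceptional set of points, for every domain and every bounded force. If the bad trajectories have Liouville measure $\epsilon$, then the points $(t,x)$ that see a fixed amount of bad velocities have measure $O(\epsilon^{41/40})$ per unit time. This is Proposition 3 for an indicator function.

Such a small gain cannot control a general quadratic term. It suffices here because the loss term absorbs most of the gain term (Lemma 4(c)), which makes the equation effectively linear at large amplitude.

The other ingredients are velocity averaging [8, 11], Povzner-type bounds with polynomial weights [1, 12], Caflisch's decomposition [3], and the hypocoercivity test functions of [2].

## 2. Transport

Let $E\in C([0,T];C^2(\bar\Omega))$. Trajectories solve $\dot x=v$, $\dot v=E$ and reflect specularly. Almost every trajectory has finitely many reflections, all transversal, and the flow preserves $dx\,dv$.

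We recall the classical argument. Extend $E$ to $\mathbb R^3$. The flow without reflections carries $dx\,dv$ to the flux measure $|v\cdot n|\,dt\,dS\,dv$, which reflection preserves. The grazing set $\{(t,x,v):x\in\partial\Omega,\ v\cdot n=0\}$ has dimension five, so the unreflected trajectories through it form a null set. Pulling back one reflection at a time, we discard all trajectories that graze after finitely many reflections.

For trajectories starting in $\{|v|\le R\}$, the sets of $k$-th impacts, $k\ge1$, are disjoint subsets of a set of finite flux measure. Hence the number of impacts is integrable, and so finite almost everywhere. The same holds backward in time. By transversality, the flows converge almost everywhere when the fields converge.

We write $DU=S$ if $U$ is absolutely continuous along almost every trajectory, across reflections too, with derivative $S$. The chain rule holds for $D$. If $U$ and $DU$ are integrable, measure preservation gives

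$$\Big[\iint U\Psi\Big]_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\iint\Psi\,DU+U\,D\Psi\tag{3}$$

for locally Lipschitz specular $\Psi$, whenever the terms are integrable. Here $D\Psi=(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)\Psi$.

## 3. Gain of integrability up to the boundary

Throughout,

$$\bar u=\int\langle v\rangle^{-2}u\,dv,\qquad r=\tfrac{41}{20}.$$

**Proposition 3.** Let $I=[t_0,t_1]$ with $|I|\le1$, and let $|E|\le1$. Let $u\ge0$, with $u^2(t_0)$ and $D(u^2)$ integrable. Suppose that

$$D(u^2)\le S_+-S_-+S,\qquad\int S_+\,dv\le\tfrac45\int S_-\,dv,$$

where $S_\pm,S\ge0$ are integrable. Put $X=\|u(t_0)\|^2+\int_I\iint S$. Then

$$\sup_I\|u\|^2\le X,\qquad\|\bar u\|_{L^r(I\times\Omega)}\le C_\Omega X^{1/2}.$$

*Proof.* Integration gives $\|u(t)\|^2+\frac15\int_{t_0}^t\iint S_-\le X$. This proves the first claim, and also $\|D(u^2)\|_{L^1}\le11X$. Normalize $X=1$. Since $r<2+\frac1{15}$, it suffices to show that for large $R$ and $\Lambda=R^{15}$,

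$$|\{(t,x):\bar u>\Lambda\}|\lesssim R^{-1}\Lambda^{-2}.\tag{4}$$

*Step 1: the boundary layer.* Let $d\in C^\infty(\bar\Omega)$ be positive in $\Omega$ and equal to the distance to $\partial\Omega$ near $\partial\Omega$. The function

$$\Psi=\min(R^2d,2)\,\langle v\rangle^{-2}\,v\cdot\nabla d$$

is bounded and vanishes on $\partial\Omega$. It satisfies $D\Psi=\omega\,1_{\{d<2R^{-2}\}}+O(1)$, where $\omega=R^2\langle v\rangle^{-2}(v\cdot\nabla d)^2$. By (3),

$$\int_I\int_{d<2R^{-2}}\int(1+\omega)u^2\lesssim1 .$$

In polar coordinates, $\int\langle v\rangle^{-4}(1+\omega)^{-1}dv\lesssim R^{-1}$ in the layer. By Cauchy–Schwarz, the integral of $\bar u^2$ over the layer is $O(R^{-1})$. This proves (4) there.

*Step 2: truncation.* Put $\ell=\Lambda/(100R)$ and $g=(\min(u,R\Lambda)-\ell)_+$. As a function of $u^2$, $g$ vanishes at $0$ and has Lipschitz constant $1/(2\ell)$. Hence

$$\sup_I\|g\|_1+\|Dg\|_{L^1}\lesssim R/\Lambda .$$

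Choose cutoffs $\zeta(x),\psi(v)$ with values in $[0,1]$ as follows. The first is $0$ for $d\le R^{-2}$ and $1$ for $d\ge2R^{-2}$, with $|\nabla\zeta|\lesssim R^2$. The second is $1$ for $|v|\le R$ and $0$ for $|v|\ge2R$, with $|\nabla\psi|\lesssim1$.

Set $G=1_I\,\zeta\psi\langle v\rangle^{-2}g$, extended by zero to $\mathbb R^7$, and $\rho_G=\int G\,dv$. Since $u\le\ell+g+u^2/(R\Lambda)$, outside the layer we have

$$\bar u\le\frac\Lambda4+CR^{-1/2}|u|_2+\frac{|u|_2^2}{R\Lambda}+\rho_G .$$

By Chebyshev's inequality, the second and third terms exceed $\Lambda/4$ only on a set of measure $O(R^{-1}\Lambda^{-2})$. It remains to treat $\rho_G$.

*Step 3: averaging.* In distributions,

$$(\partial_t+v\cdot\nabla_x)G=G_0+\operatorname{div}_vG_1,\qquad G_1=-EG.$$

Here $G_0$ is a measure, which includes the jumps at $t_0$ and $t_1$. We have

$$\|G\|_{L^2}\le1,\qquad\|G_0\|_{TV}\lesssim R^3/\Lambda,\qquad\|G_1\|_{L^1}\lesssim R/\Lambda .$$

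For $\alpha>0$, add $\alpha G$ to both sides and integrate along straight lines. This gives $\rho_G=A+A_0+\operatorname{div}_xA_1$, where

$$(A,A_0,A_1)=\int_0^\infty\!\!\int e^{-\alpha s}\,(\alpha G,\ G_0,\ sG_1)(t-s,x-sv,v)\,dv\,ds .$$

Thus $\|A_0\|_{L^1}\lesssim R^3/(\alpha\Lambda)$ and $\|A_1\|_{L^1}\lesssim R/(\alpha^2\Lambda)$. Taking the Fourier transform in $(t,x)$,

$$|\hat A(\tau,\xi)|^2=\Big|\int_{|v|\le2R}\frac{\alpha\,\hat G\,dv}{\alpha+i(\tau+v\cdot\xi)}\Big|^2\lesssim\frac{\alpha R^2}{|\xi|}\int|\hat G|^2dv .$$

Decompose $\rho_G$ into smooth Littlewood–Paley pieces in $x$. The part with frequencies $\lesssim R^9$ is bounded by $CR^{27}\sup_t\|G\|_1\lesssim\Lambda/R^2$, hence by $\Lambda/8$.

For the piece at frequency $J=2^jR^9$, $j\ge0$, take $\alpha=J^{2/3}$. That piece is then a sum of two functions, one with $L^2$ norm $O(RJ^{-1/6})$ and one with $L^1$ norm $O\big((R^3J^{-2/3}+RJ^{-1/3})/\Lambda\big)$. The sums over $j$ are $O(R^{-1/2})$ and $O(R^{-2}\Lambda^{-1})$. Chebyshev's inequality gives (4). ∎

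## 4. Collision estimates

In this section $B=\min(|v-v_*|,N)$ with $1\le N\le\infty$, and constants do not depend on $N$. Define

$$s=\frac{|v-v_*'|}{|v-v_*|},\qquad T_F^jg(v)=\iint B\,s^jg(v')F(v_*')\,d\sigma\,dv_*,$$

$$\mathcal L_Ff=2Q^+(F,f)-f\nu_F-F\nu_f .$$

Then $Q(F,F)-Q(G,G)=\mathcal L_{(F+G)/2}(F-G)$.

**Lemma 4.** Let $F,G,g\ge0$ and $p\ge2$.

**(a)** $T_F^{10}1\le\frac14\nu_F$, and

$$\int g^{p-1}T_F^{10}g\le\tfrac14\int\nu_Fg^p,\qquad\int g\,T_F^6g\le\tfrac13\int\nu_Fg^2 .$$

**(b)** $|Q^+(F,G)|_2+|F\nu_G|_2\lesssim|\langle v\rangle F|_2|\langle v\rangle G|_1$, and $|Q^+(F,G)|_\infty\lesssim|\langle v\rangle F|_2|\langle v\rangle G|_2$.

**(c)** Let $h=\langle v\rangle^{10}F$. There is an absolute constant $C_*$ such that, for all $v$ and all $\Lambda>0$,

$$\langle v\rangle^{10}Q^+(F,F)\le\tfrac{12}5T_F^{10}h+C_*\Lambda\nu_F+C_*\langle v\rangle^{-2}m_F\,\big|\langle\cdot\rangle^{-2}h1_{h>\Lambda}\big|_2 .$$

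**(d)** For $f$ of any sign and $u=\langle v\rangle^6|f|$,

$$\langle v\rangle^{12}f\,\mathcal L_Ff\le-\nu_Fu^2+\tfrac{12}5u\,T_F^6u+u\,\Theta,\qquad\Theta\ge0,\quad|\Theta|_2\lesssim m_F\,\bar u .$$

*Proof.* Under $d\sigma$, the variable $s$ has density $2s$ on $[0,1]$. It is invariant under the exchange of pre- and post-collisional velocities. The map $\sigma\mapsto-\sigma$ swaps $v'$ with $v_*'$, and $s^2$ with $1-s^2$. Since $|v-v_*'|=s|v-v_*|$, polar coordinates about $v$ give

$$\iint s^jF(v_*')\,d\sigma\,dv_*=2\int_0^1s^{j-2}ds\int F=\frac2{j-1}\int F\qquad(j>1).\tag{5}$$

(a) We have $B\le s^{-1}\min(|v-v_*'|,N)$. So (5) gives $T_F^j1\le\frac2{j-2}\nu_F$ for $j>2$. The pre/post-collisional change of variables gives $\int T_F^jg=\frac2{j+2}\int\nu_Fg$. Now use Hölder's inequality:

$$\int g^{p-1}T^{10}_Fg\le\Big(\int g^pT_F^{10}1\Big)^{1-\frac1p}\Big(\int T_F^{10}g^p\Big)^{\frac1p},\qquad\int gT_F^6g\le\Big(\int g^2T_F^81\Big)^{\frac12}\Big(\int T_F^4g^2\Big)^{\frac12}.$$

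(b) The bound on $F\nu_G$ is immediate. Put $F_1=\langle v\rangle F$ and $G_1=\langle v\rangle G$. Since $B\le\langle v'\rangle\langle v_*'\rangle$,

$$Q^+(F,G)^2\le\iint s^{3/2}G_1(v_*')\ \iint s^{-3/2}F_1(v')^2G_1(v_*').$$

The first factor is $4|G_1|_1$ by (5). The second has $v$-integral $4|F_1|_2^2|G_1|_1$.

For the $L^\infty$ bound we may take $N=\infty$. Carleman's representation for hard spheres reads

$$Q^+(F,G)(v)=C\iint F(v+a)G(v+b)\,\delta(a\cdot b)\,da\,db=C\iint_{S^2\times S^2}F^\sharp(e)G^\sharp(e')\,\delta(e\cdot e')\,de\,de',$$

where $F^\sharp(e)=\int_0^\infty F(v+te)\,t\,dt$. By Cauchy–Schwarz, this is at most $C|F^\sharp|_{L^2(S^2)}|G^\sharp|_{L^2(S^2)}$. Also $|F^\sharp|^2_{L^2(S^2)}\le\pi|F_1|_2^2$, because $\int_{\mathbb R}\langle v+te\rangle^{-2}dt\le\pi$.

(c) From $\langle v\rangle\le\langle v_*'\rangle+s|v'-v_*'|\le s\langle v'\rangle+2\langle v_*'\rangle$ we get

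$$\langle v\rangle^j\le\tfrac65s^j\langle v'\rangle^j+C_j\langle v_*'\rangle^j .\tag{6}$$

Use (6) where $|v_*'|\le|v'|$, and its image under $\sigma\mapsto-\sigma$ elsewhere. By symmetry,

$$\langle v\rangle^{10}Q^+(F,F)\le\tfrac{12}5T_F^{10}h+C\iint_{s^2\ge1/2}B\min(\langle v'\rangle,\langle v_*'\rangle)^{10}F(v')F(v_*').$$

The part of the last integral where $h(v')\le\Lambda$ is at most $32\Lambda T_F^{10}1\le8\Lambda\nu_F$. On the rest we use

$$\min(\langle v'\rangle,\langle v_*'\rangle)^{10}\le\langle v\rangle^{-2}\langle v'\rangle^7\langle v_*'\rangle^7 .$$

That part is therefore at most $\langle v\rangle^{-2}Q^+(\langle\cdot\rangle^7F1_{h>\Lambda},\langle\cdot\rangle^7F)$. Apply the $L^\infty$ bound in (b).

(d) Apply (6) with $j=6$ to $2Q^+(|f|,F)$. This gives the claim with $\Theta=CQ^+(\langle v\rangle^6F,|f|)+\langle v\rangle^6F\nu_{|f|}$, which is bounded by (b). ∎

The proof of (c), with exponent $j\ge10$ and $\Lambda=|\langle v\rangle^jF|_\infty$, also gives

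$$\langle v\rangle^jQ^+(F,F)\le C_j\,\nu_F\,|\langle v\rangle^jF|_\infty .\tag{7}$$

## 5. Approximate solutions

Fix finite $T$ and $N$. Let $Q_N(F)$ be the collision operator with kernel $\min(|v-v_*|,N)$, multiplied by $\theta=(1+\rho/N)^{-1}$.

Let $\mathcal G_N=(-\Delta)^{-1}e^{\Delta/N}$ with the chosen boundary condition. In the Neumann case it is zero on constants. This operator is nonnegative. Its kernel is symmetric, smooth on $\bar\Omega\times\bar\Omega$, and invariant under the isometries of $\Omega$. We solve

$$DF=Q_N(F),\qquad\phi=\kappa\,\mathcal G_N(\rho-1),\qquad F(0)=\min(F_0,N)1_{|v|\le N}.\tag{8}$$

First fix $E\in C([0,T];C^2(\bar\Omega))$. The map $Q_N$ is globally Lipschitz on the nonnegative cone of $L^1$, and $\theta\nu_F\le N^2$. So the iteration

$$(D+N^2)F^{k+1}=Q_N(F^k)+N^2F^k$$

preserves nonnegativity and converges in $C([0,T];L^1)$, as in [9]. By (7) and Gronwall's lemma, $\langle v\rangle^jF$ is bounded on $[0,T]$ for every $j$.

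By Section 2 and Gronwall's lemma, $F$ depends continuously on $E$. Mass is conserved, so the new field $-\kappa\nabla\mathcal G_N(\rho-1)$ lies in a fixed ball of $C([0,T];C^3(\bar\Omega))$. By the continuity equation it is Lipschitz in time, uniformly for bounded $E$. Schauder's theorem gives a solution of (8) on $[0,T]$. Its rapid decay in $v$ justifies the computations below, and makes the norms used there continuous in time.

Set

$$f=F-\mu,\qquad a=\int f\,dv,\qquad b=\int vf\,dv,\qquad y(t)=\|f(t)\|_w,\qquad y_I=\sup_Iy .$$

The continuity equation gives

$$\frac d{dt}\int\phi a=-2\int E\cdot b,\qquad\text{and}\qquad\int\phi a\ge0.\tag{9}$$

Hence energy is conserved. For $Z\in\mathcal R$, we have $\int Z\cdot\nabla\phi=0$ by the divergence theorem. We also have $\int a\,Z\cdot\nabla\phi=0$ by the symmetry and invariance of the kernel. Hence angular momentum is conserved. So (2) holds at all times up to an error $e_N\to0$ that is independent of $T$. We take $e_N\ge1/N$.

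The heat semigroup contracts $L^p$. Elliptic regularity therefore gives, uniformly in $N$,

$$\|\phi\|_{H^1}\lesssim\|a\|\lesssim y,\qquad\|E\|_\infty\lesssim\|a\|_4 .$$

Finally, let $\mathcal L$ be $\mathcal L_\mu$ for the untruncated kernel. Then

$$Df=\mathcal Lf+E\cdot v\,\mu+\mathcal N,\qquad\mathcal N:=Q_N(F)-\mathcal Lf.\tag{10}$$

From now on, constants are independent of $N$ and $T$.

## 6. Decay with a source

**Proposition 5.** There are $\lambda,\eta_0>0$ and $C_1\ge1$, depending only on $\Omega,\kappa$, with the following property. If $\|E\|_\infty+y\le\eta_0$ on $[0,t]$, then

$$y(t)^2\le C_1^2e^{-4\lambda t}y(0)^2+C\int_0^te^{-4\lambda(t-s)}\big(\|\mathcal N\|_w^2+e_N^2\big)\,ds .$$

We use two known facts.

- **The linearized operator** [15]. Let $Lz=-\mu^{-1/2}\mathcal L(\sqrt\mu z)$. Then $L=\nu_\mu-\mathcal K$, where $\nu_\mu\simeq\langle v\rangle$ and $\mathcal K$ is bounded on $L^2$ and on every polynomially weighted $L^\infty$. Moreover $\int zLz\gtrsim|\langle v\rangle^{1/2}z^\perp|_2^2$, where $z^\perp$ is the component of $z$ orthogonal to $\sqrt\mu\,\mathrm{span}(1,v,|v|^2)$.
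- **The Korn and Lamé estimates** [2, Section 2]. Let $\nabla^s$ be the symmetric gradient. Then $\|W\|_{H^1}\lesssim\|\nabla^sW\|$ for tangent fields $W\perp\mathcal R$. For $\Xi\in L^2$ with $\Xi\perp\mathcal R$, there is a unique such $W$ with $-\operatorname{div}\nabla^sW=\Xi$ and $(\nabla^sW)n\parallel n$ on $\partial\Omega$. It satisfies $\|W\|_{H^2}\lesssim\|\Xi\|$.

*Proof. Step 1: the macroscopic part.* Put $\chi=(|v|^2-3)/\sqrt6$ and $c=\int\chi f\,dv$. Let $\Pi f=(a+b\cdot v+c\chi)\mu$ and

$$\varrho=\|f-\Pi f\|_w+\|\mathcal N\|_w+\eta_0y+e_N .$$

Let $\tilde a,\tilde c$ be $a,c$ minus their means, and let $\tilde b$ be $b$ minus its projection on $\mathcal R$. By the conservation laws, the subtracted parts are $O(e_N+y^2)=O(\varrho)$.

Let $\Psi$ be specular and polynomial of degree at most three in $v$. By (3), (10), $\mathcal L\Pi f=0$ and $\int\langle v\rangle^4|f|\,dv\lesssim|\langle v\rangle^6f|_2$,

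$$\frac d{dt}\iint f\Psi=\iint f\,\partial_t\Psi+\iint\Pi f\ v\cdot\nabla_x\Psi+\iint E\cdot v\,\mu\Psi+O(\varrho\|\Psi\|_{H^1}).\tag{11}$$

The last norm is that of the coefficients of $\Psi$. By density and difference quotients, it suffices that they be continuous in time in $H^1$ and Lipschitz in time in $L^2$.

Let $p_a,p_c$ solve the Neumann problems $-\Delta p_a=\tilde a$ and $-\Delta p_c=\tilde c$. Let $W$ solve the Lamé problem with $\Xi=\tilde b$. Apply (11) to time-independent functions $\psi(x)$, $\chi\psi(x)$ and $v\cdot V(x)$ with $V$ tangent. By duality and the Poincaré and Korn inequalities,

$$\|\partial_t\nabla p_a\|+\|\partial_t\nabla p_c\|\lesssim\|b\|+\varrho,\qquad\|\partial_t\nabla^sW\|\lesssim\|a\|+\|c\|+\varrho .$$

The boundary conditions make the following three functions specular:

$$\Psi_c=(|v|^2-5)\,v\cdot\nabla p_c,\qquad\Psi_b=\nabla^sW:(v\otimes v-\mathrm{Id}),\qquad\Psi_a=v\cdot\nabla p_a .$$

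Let $J_i=\iint f\Psi_i$. Computing the Gaussian moments in (11) gives

$$\begin{aligned}J_c'&\le-\tfrac{10}{\sqrt6}\|\tilde c\|^2+C\varrho(\|b\|+\|c\|+\varrho),\\ J_b'&\le-2\|\tilde b\|^2+C(\|c\|+\varrho)(\|a\|+\|c\|+\varrho)+C\varrho\|b\|,\\ J_a'&\le-\|\tilde a\|^2+C(\|c\|+\varrho)\|a\|+C\|b\|(\|b\|+\varrho).\end{aligned}$$

The term $\iint E\cdot v\mu\Psi$ vanishes for $\Psi_c$ and $\Psi_b$. For $\Psi_a$ it equals $-\int\phi\tilde a$, which is at most $C\varrho\|a\|$ by (9).

Set $J=J_c+\beta_0^2J_b+\beta_0^3J_a$ with $\beta_0$ small. By Young's inequality, for some $c_0>0$ and all small $\eta_0$,

$$|J|\lesssim y^2,\qquad J'+c_0y^2\lesssim\|f-\Pi f\|_w^2+\|\mathcal N\|_w^2+e_N^2 .\tag{12}$$

*Step 2: splitting.* Let $\mathcal A=A1_{|v|\le A}$, with $A$ a large constant. Define $z$ by

$$Dz-\tfrac12(E\cdot v)z+Lz=E\cdot v\sqrt\mu+\mathcal A\,(\mu^{-1/2}f-z),\qquad z(0)=0 .$$

For small $\eta_0$ we have $\nu_\mu-\frac12E\cdot v\ge0$. Duhamel iteration then gives a solution that is bounded with every polynomial weight. The function $f_1=f-\sqrt\mu z$ satisfies

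$$Df_1=\mathcal Lf_1-\mathcal Af_1+\mathcal N,\qquad f_1(0)=f(0).$$

By Lemma 4(a) and (d),

$$\int\langle v\rangle^{12}f_1\mathcal Lf_1\,dv\le\int\big(C-\tfrac15\nu_\mu\big)\langle v\rangle^{12}f_1^2\,dv .$$

Since $\nu_\mu\to\infty$ as $|v|\to\infty$, we can fix $A$ so that

$$\tfrac d{dt}\|f_1\|_w^2+\|f_1\|_w^2\le\|\mathcal N\|_w^2 .\tag{13}$$

The definitions give

$$y\lesssim\|z\|+\|f_1\|_w,\qquad\|z\|\lesssim\|z^\perp\|+y+\|f_1\|_w,\qquad\|f-\Pi f\|_w\lesssim\|z^\perp\|+\|f_1\|_w .\tag{14}$$

Multiply the equation for $z$ by $2z$ and integrate. Note that $\iint E\cdot v\sqrt\mu z=\int E\cdot b+O(y\|f_1\|_w)$. Using (9) and the coercivity of $L$, we get for some $c_1>0$

$$\frac d{dt}\Big(\|z\|^2+\int\phi a\Big)+c_1\|z^\perp\|^2\lesssim\eta_0\|z\|^2+\|f_1\|_w(\|f_1\|_w+\|z\|).\tag{15}$$

*Step 3: a Lyapunov functional.* Put

$$\mathcal E=\beta^{-2}\|f_1\|_w^2+\|z\|^2+\int\phi a+\beta J .$$

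Choose $\beta$ small, and then $\eta_0\ll\beta$. By (12)–(15), $\mathcal E\simeq\|f_1\|_w^2+\|z\|^2$ and

$$\mathcal E'+4\lambda\mathcal E\lesssim\|\mathcal N\|_w^2+e_N^2$$

for some $\lambda>0$. Since $y^2\lesssim\mathcal E$ and $\mathcal E(0)\lesssim y(0)^2$, the claim follows. ∎

## 7. Two nonlinear estimates

Assume that on $[0,T']\subset[0,T]$,

$$\|m_F(t)\|_{200}\le K,\qquad y(t)\le\eta e^{-\lambda t},\qquad\eta\le1 .\tag{H}$$

Interpolating $\|a\|_4$ between $L^2$ and $L^{200}$ gives

$$\|E\|_\infty\le C_Ky^{1/3}.\tag{16}$$

We take $\eta$ so small, depending on $K$, that $\|E\|_\infty+y\le\min(\eta_0,1)$. In this section constants may depend on $M$ and $K$.

**Proposition 6.** Let $g=(\langle v\rangle^{10}F-M)_+$. There is an absolute $\gamma>0$ such that, under (H), for every $p\in[200,\infty)$ and $t\le T'$,

$$1+\|g(t)\|_p^p\le e^{C_p\eta^\gamma}\big(1+\|g(0)\|_p^p\big).$$

*Proof.* Let $h=\langle v\rangle^{10}F$ and $u=g^{p/2}$. At a point where $g>0$, apply Lemma 4(c) with a level depending on that point:

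$$\Lambda=\frac{h(t,x,v)}{5C_*}.$$

By Lemma 4(a), $T_F^{10}h\le T_F^{10}g+\frac14M\nu_F$. Also

$$\big|\langle\cdot\rangle^{-2}h1_{h>\Lambda}\big|_2\le\Lambda^{1-p/2}\big|\langle\cdot\rangle^{-2}h^{p/2}\big|_2\le C_p\,h(v)^{1-p/2}(1+|u|_2).$$

Since $\frac35M+\frac15h-h\le-\frac45g$, on $\{g>0\}$ we obtain

$$Dg\le\theta\big(\tfrac{12}5T_F^{10}g-\tfrac45\nu_Fg\big)+C_p\langle v\rangle^{-2}m_F\,h^{1-p/2}(1+|u|_2)+10|E|\langle v\rangle^{-1}h .$$

Multiply by $pg^{p-1}$ and use $g^{p-1}h^{1-p/2}\le u$. This gives $D(u^2)\le S_+-S_-+S$, with

$$S_+=\tfrac{12}5p\,\theta g^{p-1}T_F^{10}g,\qquad S_-=\tfrac45p\,\theta\nu_Fg^p,$$

$$S=C_p\,m_F(1+|u|_2)\langle v\rangle^{-2}u+C_p|E|(u^2+\langle v\rangle^{-p}).$$

By Lemma 4(a), $\int S_+dv\le\frac34\int S_-dv$. So Proposition 3 applies on any interval $I=[t_0,t_1]\subset[0,T']$ of length at most $1$. Put $Y=1+X$.

We next extract a small factor. On $\{g>0\}$ we have $\langle v\rangle^{10}f\ge M/2$, so $\iint\langle v\rangle^{-8}1_{g>0}\lesssim y^2$. Since $\langle v\rangle^{-16/5}$ is integrable, Hölder's inequality gives $\iint\langle v\rangle^{-4}1_{g>0}\lesssim y^{1/3}$. Hence

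$$\|\bar u\|_{L^1(I\times\Omega)}\lesssim y_I^{1/6}Y^{1/2}.$$

As $\frac{200}{99}<r$, interpolation with Proposition 3 gives

$$\|\bar u\|_{L^{200/99}(I\times\Omega)}\lesssim y_I^\gamma Y^{1/2}$$

for an absolute $\gamma\in(0,\frac16)$.

Now estimate $\int_I\iint S$ using (16) and Hölder's inequality with $\frac1{200}+\frac12+\frac{99}{200}=1$. We find

$$Y\le1+\|u(t_0)\|^2+C_p|I|^{1/2}y_I^\gamma\,Y .$$

Choose $\tau\le1$ with $C_p\tau^{1/2}\le\frac12$. For $|I|\le\tau$,

$$1+\sup_I\|u\|^2\le Y\le(1+y_I^\gamma)\big(1+\|u(t_0)\|^2\big).$$

Multiply over consecutive intervals of length $\tau$. By (H), $\sum_Iy_I^\gamma\le\eta^\gamma/(1-e^{-\gamma\lambda\tau})$, which proves the claim. ∎

**Proposition 7.** Under (H), with $\delta=1/500$, every interval $I\subset[0,T']$ of length at most $1$ satisfies

$$\int_I\|\mathcal N\|_w^2\lesssim y_I^{2+2\delta}+N^{-2}.$$

*Proof.* Let $u=\langle v\rangle^6|f|$ and $H=(F+\mu)/2$. With the truncated kernel, $Df=\theta\mathcal L_Hf+E\cdot v\mu$. By Lemma 4(a) and (d), Proposition 3 applies with

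$$S_-=2\theta\nu_Hu^2,\qquad S_+=\tfrac{24}5\theta\,uT_H^6u,\qquad\int S\,dv\lesssim m_H\,\bar u\,|u|_2+|E|(|u|_2^2+|u|_2).$$

Since $\frac1{200}+\frac1r+\frac12<1$ and $\|E\|\lesssim y$, we get $X\lesssim y_I^2+X^{1/2}y_I$. Therefore

$$\|\bar u\|_{L^r(I\times\Omega)}\lesssim y_I .$$

Write $\mathcal N=Q(f,f)+\big(Q_N(F)-Q(F,F)\big)$, where $Q$ is untruncated. Lemma 4(b) and $\langle v\rangle^2\le\langle v'\rangle^2+\langle v_*'\rangle^2$ give

$$|\langle v\rangle^6Q(f,f)|_2\lesssim|\langle v\rangle^7f|_2\,\bar u\lesssim|u|_2^{1/2}\,\bar u^{1/2+\delta}\,(1+m_F)^{1-\delta}.$$

Here we used $|\langle v\rangle^7f|_2^2\lesssim|u|_2(1+m_F)$ and $\bar u\lesssim1+m_F$. One checks that

$$\frac14+\frac{1/2+\delta}r+\frac{1-\delta}{200}<\frac12 .$$

By Hölder's inequality, the $L^2(I\times\Omega)$ norm of this term is $O(y_I^{1+\delta})$.

The kernels of $Q$ and $Q_N$ differ by at most $(|v-v_*|^2+\rho|v-v_*|)/N$. Lemma 4(b) then gives

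$$|\langle v\rangle^6(Q_N(F)-Q(F,F))|_2\lesssim N^{-1}(1+m_F)^3,\tag{17}$$

which is $O(N^{-1})$ in $L^2(\Omega)$. ∎

## 8. Proofs of the theorems

### Uniform bounds

We may assume $F_0\ne\mu$. Since $m_F\lesssim M+|g|_{200}$, we can fix $K=K(M)$ such that

$$1+\|g\|_{200}^{200}\le2(1+M^{200})\quad\Longrightarrow\quad\|m_F\|_{200}\le K/2 .$$

Put $\eta=4C_1\|F_0-\mu\|_w$. For large $N$ we have $C_1y(0)\le\eta/2$, so (H) holds strictly at $t=0$. Let $[0,T']$ be the maximal subinterval of $[0,T]$ on which it holds.

If $\varepsilon$ is small, Proposition 6 with $p=200$ gives $\|m_F\|_{200}\le K/2$ on $[0,T']$. Propositions 5 and 7, summed over unit intervals, give

$$y(t)^2\le\big(\tfrac14+C_M\eta^{2\delta}\big)\eta^2e^{-2\lambda t}+C_Me_N^2 .$$

This is at most $\frac12\eta^2e^{-2\lambda t}$ if $\varepsilon=\varepsilon(M)$ is small and $N$ is large, depending on $T$ and $F_0$. By continuity $T'=T$. Thus (H), (16), and Proposition 6 for every $p$ hold on $[0,T]$.

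### Proof of Theorem 1

Take $T=k\to\infty$ and corresponding $N_k\to\infty$, and call the solutions $F_k$. Locally in time, $F_k$, $E_kF_k$ and $Q_{N_k}(F_k)$ are bounded in $L^2$. The equation gives weak equicontinuity in time. So along a subsequence, $F_k(t)\rightharpoonup F(t)$ in $L^2$ for every $t$.

We use the averaging lemma of [8]: if $G,G_0,G_1\in L^2$ and $(\partial_t+v\cdot\nabla_x)G=G_0+\operatorname{div}_vG_1$, then $\int G\psi\,dv$ is bounded in $H^{1/4}_{t,x}$ for each $\psi\in C_c^\infty$. Apply it after localizing inside $(0,\infty)\times\Omega$. Together with $\|m_{F_k}\|_{200}\le K$, it gives

$$\int F_k\psi\,dv\to\int F\psi\,dv\quad\text{strongly in }L^4((0,T)\times\Omega)$$

for every $T$. The same bound controls large velocities. Hence $\rho_k\to\rho$ in $L^4$, and $E_k\to E$ in $L^4_tL^\infty_x$.

Next,

$$\int Q(F_k,F_k)\psi\,dv=\iint F_k(v)F_k(v_*)\,\tilde\psi(v,v_*)\,dv\,dv_*,$$

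where $\tilde\psi$ is continuous and $|\tilde\psi|\lesssim|v-v_*|$. Truncate large velocities and approximate $\tilde\psi$ uniformly by sums of products. With (17), this gives $Q_{N_k}(F_k)\rightharpoonup Q(F,F)$ in $L^2$, locally in time.

We can now pass to the limit in (3), so $F$ is a weak solution. The bounds (H) and Proposition 6 pass to the limit by convexity, and (16) follows from them as before. The conservation laws pass to the limit because large velocities are controlled and $(-\Delta)^{-1}$ is compact on $L^2$. This proves Theorem 1 with $C_0=4C_1$. ∎

### Proof of Theorem 2

When $\kappa=0$, the billiard flow $\Phi_t$ does not depend on $k$. The identity

$$F_k(t)\circ\Phi_t=F_k(0)+\int_0^tQ_{N_k}(F_k)(s)\circ\Phi_s\,ds$$

passes to the weak limit in $L^2$. So $F$ is mild.

Let $G$ be another solution in the stated class. Put $H=(F+G)/2$ and $u=\langle v\rangle^6|F-G|$. Then $D(F-G)=\mathcal L_H(F-G)$, and $D(u^2)$ is integrable by Lemma 4(b). As in Proposition 7, Proposition 3 applies with $\int S\,dv\lesssim m_H\,\bar u\,|u|_2$. Hence

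$$X\le\|u(t_0)\|^2+C|I|^{1/2}\sup_I\|m_H\|_{200}\,X .$$

On a short interval, $u(t_0)=0$ forces $X=0$. Iterating gives $F=G$. ∎
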